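# Elliptic stable envelopes and 3d mirror symmetry for cyclic quivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove 3d mirror symmetry of elliptic stable envelopes for all Nakajima varieties of affine type $A$, in all equivariant chambers. In particular, $\mathrm{Hilb}(\mathbb C^2,n)$ is self-dual. For these varieties this removes the mirror symmetry hypothesis from the factorization theorem of Kononov and Smirnov, and from their derivation of the Gorsky–Neguț conjecture. The proof identifies stable envelopes with coefficients of elliptic Demazure–Lusztig operators of the affine symmetric group.

## Introduction

### 0.1 Introduction

As $q\to0$, elliptic stable envelopes [AO] with shifted Kähler parameters degenerate to K-theory. The main theorem of Kononov's thesis [K], obtained with Smirnov [KS1, KS2], describes this limit on a wall. It is the product of the K-theoretic stable envelopes of $X$ and those of a subvariety of the mirror $X^!$. The theorem assumes that the elliptic restriction matrices of $X$ and $X^!$ are transposes of each other after equivariant and Kähler parameters are exchanged.

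This hypothesis was proved for cotangent bundles of Grassmannians and full flag varieties [RSVZ1, RSVZ2] and for hypertoric varieties [SZ]. Botta and Rimányi proved it for all bow varieties of finite type $A$ [BR]. These results do not cover the Hilbert scheme, which is the main application in [K].

The self-duality of the Hilbert scheme is quoted in [K] from a talk. It appears as Conjecture 1 in [S], where unpublished work in progress is mentioned. Lyu and Rimányi [LR] treat the affine type $A$ statement as conjectural and prove the $\hbar=0$ part of the corresponding identity of quadratic forms. They also point to work of Botta and Rimányi on the affine case, which we have not seen. Self-duality of the quantum K-ring and of the vertex series of the Hilbert scheme is treated in [KZ] and [W].

We prove the hypothesis for every cyclic quiver variety (Theorem 0.1). The factorization theorem then holds for them unconditionally (Corollary 4.2).

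Several ideas are borrowed.

- Deducing mirror symmetry from full flags by fusion is the strategy of [BR].
- The operators we use come from [SU, RW1]. For finite Weyl groups, Lemma 2.1(2) is the duality of [RW2, LZZ].
- Truncated Maya diagrams and level-rank duality are used as in [U, GR]. A related trigonometric construction is in [BG].
- We use the residue description of Hecke algebras [GKV] and the rigidity argument of [AO].

The main new step is Theorem 3.1, which compares the algebraic matrix with the geometric one, pole by pole.

We do not treat affine bow varieties that are not quiver varieties. Except for the Hilbert scheme, we do not prove that mirror symmetry exactly reverses the attracting order. A weak form of this is proved in [LR], and the factorization theorem does not need the exact form.

### 0.2 Notation on characters

We write the elliptic curve additively as $\mathbb C/\Lambda$, and $\vartheta$ is an odd theta function with simple zeros on $\Lambda$. For $K=\sum n_ie^{u_i}$ put
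$$K^\vee=\sum n_ie^{-u_i},\quad \vartheta(K)=\prod\vartheta(u_i)^{n_i},\quad c(K)=\sum n_iu_i,\quad Q(K)=\sum n_iu_i^2 .$$
A function with the automorphy factors of $\vartheta(K)$ has *degree* $Q(K)$. Replacing $\vartheta(u)$ by $e^{\gamma u^2}\vartheta(u)$ is a change of trivialization: it multiplies a section of degree $Q$ by $e^{\gamma Q}$.

The symbol $[\mathcal P]$ is $1$ if $\mathcal P$ holds and $0$ otherwise. We write "const" for anything independent of the fixed point.

### 0.3 Set-up

Fix $r,\ell\ge1$ and integers $s_k$, $k\in\mathbb Z$, with $s_{k+r}=s_k+\ell$. Let $X$ be a nonempty Nakajima variety of the cyclic quiver with vertex set $\mathbb Z/\ell$, dimension vector $\mathsf v$, and framing lines at $s_0,\dots,s_{r-1}$. Stable representations are those generated by the framing. Other generic stability conditions reduce to this one by transposition and reflection functors [N].

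The torus $\mathsf T=\mathsf A\times\mathbb C^\times_h$ acts on $X$. The coordinates $a_0,\dots,a_{r-1}$ of $\mathsf A$ scale the framing, and one more coordinate $a$ scales an edge. Unroll the quiver by setting
$$a_{k+r}=a_k+a,\qquad V_{m+\ell}=e^aV_m,\qquad W_m=\sum_{k:\,s_k=m}e^{a_k}.$$
The tangent bundle is
$$N=P+e^hP^\vee,\qquad P=\sum_{m=0}^{\ell-1}\left(W_m^\vee V_m+V_m^\vee V_{m+1}-V_m^\vee V_m\right).\tag{1}$$

The finite set $F=X^{\mathsf A}$ consists of sequences of partitions $\mu^k=\mu^{k+r}$. Put $t_1=a/\ell$ and $t_2=h-t_1$. The box $(i,j)\in\mu^k$ contributes to $V_m$, where $m=s_k+j-i$, the weight
$$a_k-(i-1)h=(a_k-s_kt_1)+mt_1-(j-1)t_1-(i-1)t_2.\tag{2}$$
Each tangent weight lies in $a_{k'}-a_k+\mathbb Zh$ for some $k\ne k'$. If $k\equiv k' \pmod r$, the arm–leg formula shows that it equals $it_1-jt_2$ with $ij\ge0$.

Write $N_\mu=N^+_\mu+N^-_\mu$, where $N^+_\mu$ collects the weights with $k<k'$. Let $\mathrm{Stab}_\pm$ be the elliptic stable envelope for which $N^\pm$ is repelling. Every chamber arises this way: sort the unrolled framing weights by a generic cocharacter. Put
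$$T^\pm_{\lambda\mu}=\frac{\mathrm{Stab}_\pm(\lambda)|_\mu}{\vartheta(N_\mu^\pm)},\qquad T^\pm_{\lambda\lambda}=1 .$$
If $z_m$ is the Kähler parameter of $\det V_m$ for the polarization $P$, we use the coordinates
$$\alpha_k=a_k-a_{k-1}-\tfrac h2(s_k-s_{k-1}),\qquad \zeta_m=z_m+\tfrac h2(\operatorname{rk}W_m+\mathsf v_{m-1}-\mathsf v_{m+1}).$$

### 0.4 The dual variety

The *Maya diagram* of $\mu$ is the set of *beads* $(k,\ s_k+\mu^k_i-i)$, with $k\in\mathbb Z$ and $i\geq1$. It is invariant under translation by $(r,\ell)$. The cell $(k,m)$ lies in *row* $k$ and *column* $m$. Let
$$d(k,m)=\lfloor k/r\rfloor-\lfloor m/\ell\rfloor .$$

Fix a large integer $D$ and delete the cells with $d>D$, all of which are beads. These are the cells with $m<f_k:=\ell(\lfloor k/r\rfloor-D)$. Row $k$ retains $L_k=s_k-f_k$ beads. Let $M_m$ be the number retained by column $m$.

A box of $V_m$ moves a bead from column $m-1$ to column $m$. Hence the $M_m$ determine the differences $\mathsf v_m-\mathsf v_{m+1}$, and the sum of $d$ over one period of beads determines $\mathsf v_0$. So *$F$ is the set of periodic subsets of $\{d\le D\}$ with given row sums, column sums and $\sum d$.*

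This description is preserved by the reflection $(k,m)\mapsto(-1-m,-1-k)$, which exchanges $r$ and $\ell$. The reflection therefore defines a cyclic quiver variety $X^!$, with $r$ vertices and $\ell$ framing lines, and a bijection $\mu\mapsto\mu^!$ of fixed points. We have $X^{!!}=X$.

**Theorem 0.1.** *There are signs $\epsilon_\mu$ such that for all $\lambda,\mu\in F$*
$$T^+_{\lambda\mu}(X)=\epsilon_\lambda\epsilon_\mu\,T^-_{\mu^!\lambda^!}(X^!),\qquad\text{where }\ \alpha^!_k=\zeta_{-k},\quad \zeta^!_m=-\alpha_{-m},\quad h^!=h .$$

## 1. Elliptic stable envelopes

We use three facts from [AO]; see also [O].

**(S1)** If $T^+_{\lambda\mu}\neq0$ and $\lambda\ne\mu$, then $\mu$ lies in the full attracting set of $\lambda$. So the weight of the ample bundle $\bigotimes\det V_m$ on the cocharacter $a_k=k$ is larger at $\mu$ than at $\lambda$.

**(S2)** $\mathrm{Stab}_\pm(\lambda)$ is a section of a line bundle on $\mathrm{Ell}_{\mathsf T}(X)$. Its degree is $\frac12Q(N)+2\sum\zeta_mc(V_m)$, up to terms free of Chern roots. Its poles lie on divisors that depend only on $(\zeta,h)$ and involve $\zeta$. The scheme $\mathrm{Ell}_{\mathsf T}(X)$ is finite and flat over $\mathrm{Ell}_{\mathsf T}(pt)$. By [MN], the Chern roots embed it in $\mathrm{Ell}_{\mathsf T}(pt)\times\prod S^{\mathsf v_m}(\mathbb C/\Lambda)$.

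**(S3)** By [AO, Proposition 3.4], $\sum_\mu T^+_{\lambda\mu}(\zeta)\,T^-_{\nu\mu}(-\zeta)=\delta_{\lambda\nu}$. This sum is the pushforward of a class with proper support. It therefore stays holomorphic in the equivariant parameters when a local function on $\mathrm{Ell}_{\mathsf T}(X)$ is inserted.

Tangent weights come in pairs $u,\ h-u$. Hence (S2) gives
$$\deg T^+_{\lambda\mu}=G_\lambda-G_\mu,\qquad G_\mu=h\,c(N_\mu^+)-2\sum_{m=0}^{\ell-1}\zeta_m\,c(V_m|_\mu).\tag3$$
Let $\mathrm{ht}(\mu)$ be the value of $G_\mu$ at $h=0$, $a_k=k$, $\zeta_m=1$. By (S1), a nonzero off-diagonal entry $T^+_{\lambda\mu}$ has $\mathrm{ht}(\mu)<\mathrm{ht}(\lambda)$.

## 2. Elliptic Demazure–Lusztig operators

### 2.1 The matrix $E$

Let $\mathfrak S$ be the group of bijections $w:\mathbb Z\to\mathbb Z$ with $w(i+L)=w(i)+L$. It has simple reflections $\sigma_i=(i,i+1)$, a length $|w|$ and the Bruhat order.

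Take variables with $x_{i+L}=x_i+a$ and $y_{i+L}=y_i+a^*$. Put $(xw)_j=x_{w(j)}$ and $(wf)(x)=f(xw)$. The *roots* are the forms $\beta=x_{i'}-x_i$ with $i\not\equiv i' \pmod L$, and $\beta_i(x)=x_{i+1}-x_i$.

An *operator* is a finite sum $\Psi=\sum c_v\,v$ with meromorphic coefficients. Define
$$\kappa(u)=\frac{\vartheta(u-h)}{\vartheta(u)},\qquad b(u,t)=\frac{\vartheta(h)\vartheta(u+t)}{\vartheta(u)\vartheta(t)},\qquad g(u)=\kappa(u)\kappa(-u).$$
An *inversion* of $v$ is a pair $i<i'$, taken modulo $L$, with $v^{-1}(i)>v^{-1}(i')$. Let $\kappa_v=\prod\kappa(x_{i'}-x_i)$ over all inversions, and let $\hat v=\kappa_vv$. Then $\hat u\hat v=\widehat{uv}$ when lengths add, and $\hat\sigma_i^2=g(\beta_i(x))$.

The operators $R_i(t)=\hat\sigma_i+b(\beta_i(x),t)$ satisfy [SU, RW1]
$$R_i(-t)R_i(t)=g(t),\qquad R_i(t)R_{i+1}(t+t')R_i(t')=R_{i+1}(t')R_i(t+t')R_{i+1}(t),$$
the second relation for $L\ge3$. So there are well-defined operators $R_w(y)$ with $R_w=w$ if $|w|=0$, with $R_{\sigma_i}(y)=R_i(\beta_i(y))$, and with $R_{uv}(y)=R_u(yv^{-1})R_v(y)$ when lengths add. Write
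$$R_w(y)=\sum_{v\le w}E_{wv}(x,y)\,\hat v .$$
The matrix $E$ is unitriangular. Let $\bar E$ be its inverse.

**Lemma 2.1.**

1. *$E_{wv}$ has poles only where a root of $x$ or of $y$ lies in $\Lambda$. Its degree is $Q_w-Q_v$, where*
$$Q_v=|v|h^2+\frac1{aa^*}\sum_{j \bmod L}\left(a^*x_{v(j)}-ay_j\right)^2 .$$
2. $\bar E_{vw}(x,y)=(-1)^{|v|-|w|}E_{v^{-1}w^{-1}}(y,x)$.

*Proof.* Let $\sigma$ be a simple reflection with root $\beta$. For $w\sigma>w$ the definition gives
$$E_{w\sigma,v}(x,y)=b(\beta(xv),\beta(y))\,E_{wv}(x,y\sigma)+g(\beta(xv))^{[v\sigma>v]}\,E_{w,v\sigma}(x,y\sigma).$$
We have $\deg b(u,t)=h^2+2ut$ and $\deg g=2h^2$. At $h=0$ we have $Q_v(x,y\sigma)=Q_{v\sigma}(x,y)$ and, for any reflection $(j,j')$,
$$Q_{v\cdot(j,j')}-Q_v=2(x_{v(j')}-x_{v(j)})(y_{j'}-y_j).\tag4$$
Part 1 follows by induction on $|w|$.

For $\sigma v>v$, multiply $\hat v=\sum_w\bar E_{vw}R_w(y)$ on the left by $\hat\sigma$. In the term with index $w$, substitute $\hat\sigma=R_\sigma(yw^{-1})-b(\beta(x),\beta(yw^{-1}))$. This gives
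$$\bar E_{\sigma v,w}(x,y)=-b(\beta(x),\beta(yw^{-1}))\,\bar E_{vw}(x\sigma,y)+g(\beta(yw^{-1}))^{[\sigma w>w]}\,\bar E_{v,\sigma w}(x\sigma,y).$$
Since $b$ is symmetric, both sides of part 2 obey the same recursion. They agree when $|v|=0$. $\square$

### 2.2 Fusion

Take $L=\sum_{k=0}^{r-1}L_k=\sum_{m=0}^{\ell-1}M_m$. Cut $\mathbb Z$ into consecutive intervals $I_k$ of lengths $L_k$, and also into consecutive intervals $J_m$ of lengths $M_m$, with $\min I_0=\min J_0=0$. Let $\mathfrak S_I,\mathfrak S_J$ be the corresponding parabolic subgroups, with longest elements $w_I,w_J$.

Call $v$ *left minimal* if it is minimal in $\mathfrak S_Iv$. Call it *right minimal* or *right maximal* if it is so in $v\mathfrak S_J$. Let $\mathcal F$ be the set of elements that are left minimal and right maximal.

We specialize the variables so that
$$\beta_i(x)=h\quad(\sigma_i\in\mathfrak S_I),\qquad \beta_j(y)=-h\quad(\sigma_j\in\mathfrak S_J).\tag5$$
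No root vanishes identically on this locus. Write $\Psi|$ for $\Psi$ with its coefficients specialized. Since $\kappa(h)=0$ and $R_j(-h)=\kappa(\beta_j(x))(\sigma_j-1)$, we have:

**(F1)** $\hat v|\ne0$ exactly when $v$ is left minimal, and $(R_i(t)\Psi)|=b(h,t)\,\Psi|$ for $\sigma_i\in\mathfrak S_I$.

**(F2)** If $w$ is right maximal, then $R_w(y)$ is *alternating*: $c_{v\sigma_j}=-c_v$ for $\sigma_j\in\mathfrak S_J$.

Let $A=(E_{\lambda\mu}(x,y))_{\lambda,\mu\in\mathcal F}$ under (5). Put $x'=xw_I$ and $y'=yw_J$.

**Proposition 2.2.** $(A^{-1})_{\lambda\mu}=\bar E_{w_I\lambda w_J,\;w_I\mu w_J}(x',y')$.

*Proof.* First let $x$ be generic. If $u$ is right minimal, then $R_u(y')R_{w_J}(y)=R_{uw_J}(y)$. Otherwise this product contains a factor $R_j(h)R_j(-h)=g(h)=0$. So for right minimal $v$,
$$\hat v\,R_{w_J}(y)=\sum_{u\text{ right minimal}}\bar E_{vu}(x,y')\,R_{uw_J}(y).$$
The only right maximal term on the left is $\widehat{vw_J}$, with coefficient $1$. Hence the matrices $(\bar E_{vu}(x,y'))$ and $(E_{vw_J,uw_J}(x,y))$, indexed by right minimal elements, are mutually inverse.

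Now exchange the roles of $(x,I)$ and $(y,J)$ using Lemma 2.1(2). For $x$ as in (5), we find that $(E_{vu}(x,y'))$ and $(\bar E_{w_Iv,w_Iu}(x',y'))$, indexed by left minimal elements, are mutually inverse. By (F1), for left minimal $v$,
$$\hat v|=\sum_{u\text{ left minimal}}\bar E_{w_Iv,w_Iu}(x',y')\,R_u(y')| .$$
Take $v=\lambda w_J$ and multiply on the right by $R_{w_J}(y)$. Only right minimal $u$ survive.

Suppose such a $u$ has $uw_J\notin\mathcal F$. Then some $I_k\cap uJ_m$ has at least two elements. Since $u$ increases on $J_m$ and $u^{-1}$ increases on $I_k$, we get $u\sigma_j=\sigma_iu$ for some $\sigma_j\in\mathfrak S_J$ and $\sigma_i\in\mathfrak S_I$. Thus $R_u(y')R_j(-h)=R_i(-h)R_u(y'\sigma_j)$. The operator $R_{w_J}(y)$ has $R_j(-h)$ as a left factor, and $b(h,-h)=0$. So this term vanishes by (F1).

The remaining terms have $u=\mu w_J$ with $\mu\in\mathcal F$. Comparing the coefficients at elements of $\mathcal F$ proves the claim. $\square$

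## 3. Identification of the matrix $A$

Take a truncated Maya diagram. Label the beads of row $k$ by $I_k$ in increasing order of $m$. Label the beads of column $m$ by $J_m$ in decreasing order of $k$. The map from column labels to row labels is an element of $\mathcal F$. This identifies $\mathcal F$ with the set of all periodic diagrams having row sums $L_k$ and column sums $M_m$.

The subset $F\subset\mathcal F$ is cut out by two conditions: $\sum_{j\bmod L}(v(j)-j)=L\sum d$ has a prescribed value, and $v(j)<DL$ for all $j<0$. Both persist when $v$ decreases in the Bruhat order. So $F$ is a lower set in $\mathcal F$, and restriction to $F$ commutes with inverting $A$. From now on $A$ denotes this restriction.

Let $\bar x_k$ and $\bar y_m$ be the means of $x$ on $I_k$ and of $y$ on $J_m$. We complete (5) by $x_{\max I_k}=a_k$, which gives the first formula below, and by the second formula:
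$$\bar x_k-\bar x_{k-1}=\alpha_k+[r\mid k]\,\tfrac{\ell h}2,\qquad \bar y_m-\bar y_{m-1}=\zeta_m+[\ell\mid m]\,\tfrac{rh}2 .\tag6$$

**Theorem 3.1.** *If $D$ is large enough, then $T^+=A$.*

We will show that $T^+A^{-1}$ has no poles in the equivariant parameters, and then apply rigidity.

### 3.1 Characters

Give the bead with row label $i$ the weight $x_i$. For $\mu\in F$, let $\Xi_{km}$ be the character of the bead at $(k,m)$, or $0$ if there is none. Let $V_{km}$ be the contribution of $\mu^k$ to $V_m$. With $\tilde a_k=a_k-s_kh$, set
$$\Xi^0_{km}=[f_k\le m<s_k]\,e^{\tilde a_k+(m+1)h},\quad W_{km}=[m=s_k]\,e^{\tilde a_k+mh},\quad W'_{km}=[m=f_k]\,e^{\tilde a_k+mh}.$$
Here $\Xi^0$ corresponds to empty partitions. Omitting the index $k$ means summing over $k\in\mathbb Z$. We have
$$\Xi_{km}=\Xi^0_{km}+V_{km}-V_{k,m+1},\qquad \Xi^0_{k,m-1}-e^{-h}\Xi^0_{km}=W_{km}-W'_{km}.\tag7$$
Taking ranks gives
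$$M_m-M_{m-1}+\operatorname{rk}W'_m\equiv\operatorname{rk}W_m+\mathsf v_{m-1}-\mathsf v_{m+1}\pmod 2.\tag8$$

Pairs of rows are taken modulo simultaneous translation by $r$. Define
$$\Omega_{kk'}=\sum_{m'<m}\Xi_{km}^\vee\Xi_{k'm'}-e^{-h}\sum_{m'\le m}\Xi^\vee_{km}\Xi_{k'm'},$$
and define $\Omega^0_{kk'}$ in the same way from $\Xi^0$.

**Lemma 3.2.** *Let $(N^\vee)_{kk'}$ collect the terms of $N_\mu^\vee$ whose dualized factor comes from row $k$ and whose other factor comes from row $k'$. Then*
$$\Omega_{kk'}=\Omega^0_{kk'}+(N^\vee)_{kk'}-\sum_m\left(V_{km}^\vee W'_{k'm}+e^{-h}W'^{\vee}_{km}V_{k'm}\right).$$
*Every weight of $\Omega^0_{kk'}$ has the form $\tilde a_{k'}-\tilde a_k-nh$ with $n\ge1$.*

*Proof.* We suppress row indices: dualized factors belong to row $k$ and the others to row $k'$. Put $S_m=\sum_{m'\le m}(W_{m'}-W'_{m'})$. By (7),
$$\Omega_{kk'}=\sum_m(\Xi^0_m+V_m-V_{m+1})^\vee\,(S_m-V_m+e^{-h}V_{m+1}).$$
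The part without $V$ is $\Omega^0_{kk'}=\sum_m\Xi_m^{0\vee}S_m$, whose weights have $n=m+1-m'\geq1$. After summation by parts and another use of (7), the linear part is
$$\sum_m V_m^\vee(W_m-W'_m)+e^{-h}(W_m-W'_m)^\vee V_m .$$
The quadratic part is
$$\sum_m V_{m+1}^\vee V_m+e^{-h}V_m^\vee V_{m+1}-(1+e^{-h})V_m^\vee V_m .$$
Now compare with (1). $\square$

Put
$$B=\sum_{m=0}^{\ell-1}V_m^\vee W'_m,\qquad \Delta_v=\prod_{m=0}^{\ell-1}\ \prod_{j<j'\in J_m}\vartheta(x_{v(j)}-x_{v(j')}).$$
If $V_{km}$ and $W'_{k'm}$ are both nonzero, then $k'-k=rD+O(1)$. So for large $D$,
$$\sum_{k<k'}\Omega_{kk'}=\sum_{k<k'}\Omega^0_{kk'}+(N^-_\mu)^\vee-B_\mu.\tag9$$
The inversions of $\mu$ are the pairs of beads $(k,m),(k',m')$ with $k<k'$ and $m'\le m$. Those with $m'=m$ give the factors of $\Delta_\mu$. Therefore
$$\kappa_\mu\Delta_\mu=\prod_{k<k'}\vartheta(\Omega_{kk'})^{-1}=C\,\frac{\vartheta(B_\mu)}{\vartheta(N_\mu^-)},\qquad C=\pm\prod_{k<k'}\vartheta(\Omega^0_{kk'})^{-1},\tag{10}$$
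and $C$ does not depend on $\mu$.

### 3.2 Degrees

**Lemma 3.3.** *The degree of $A_{\lambda\mu}$ is $G_\lambda-G_\mu$. A nonzero off-diagonal entry $A_{\lambda\mu}$ has $\mathrm{ht}(\mu)<\mathrm{ht}(\lambda)$.*

*Proof.* On $J_m$ we have $y_j=\bar y_m-(j-\bar\jmath_m)h$, where $\bar\jmath_m$ is the midpoint of $J_m$. Expanding,
$$Q_\mu=|\mu|h^2-h\sum_m\sum_{j<j'\in J_m}(x_{\mu(j)}-x_{\mu(j')})+\frac1{aa^*}\sum_m\sum_{j\in J_m}(a^*x_{\mu(j)}-a\bar y_m)^2+\text{const}.$$
The first two terms add up to $h\,c(\sum_{k<k'}\Omega_{kk'})$. By (9), this is $h\,c(N^+_\mu)+rh\,c(V_0)+\text{const}$.

Each box of $V_m$ moves a bead of the same weight from column $m-1$ to column $m$. So the third term is $-2\sum_m(\bar y_m-\bar y_{m-1})c(V_m)+\text{const}$. By (6), we get $Q_\mu=G_\mu+\text{const}$.

At $h=0$, $a_k=k$, $\zeta_m=1$, the sequences $x$ and $y$ are nondecreasing, with level sets $I_k$ and $J_m$. By (4), $Q_v$ does not decrease along an increasing Bruhat chain, and it increases whenever the double coset changes. Distinct elements of $\mathcal F$ lie in distinct double cosets. $\square$

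### 3.3 Tautological vectors

Fix $h\notin\mathbb Q\Lambda$ and a generic $\zeta$. The poles of $T^\pm$ and $A^{\pm1}$ in $\operatorname{Lie}\mathsf A$ lie on hyperplanes $\chi=\omega$, where $\omega\in\Lambda$ and $\chi$ is a character of $\mathsf T$ nontrivial on $\mathsf A$. Let $p$ be a very general point of one such hyperplane. Any character whose value at $p$ lies in $\Lambda$ is then a rational multiple of $\chi$.

Choose a primitive vector of $\Lambda$ of which $\omega$ is a multiple, and rescale it to $1$. Multiply $\vartheta$ by a suitable $e^{\gamma u^2}$ so that $\vartheta(u+1)=-\vartheta(u)$. By (3) and Lemma 3.3, this conjugates $T^+$ and $A$ by the same invertible holomorphic diagonal matrix. We have arranged that

> every character whose value at $p$ lies in $\Lambda$ takes an integer value at $p$.

Below, *periodic* means invariant under integer shifts of the variables.

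Let $\mathcal O$ be the ring of holomorphic germs at $p$. A *block* is a class of fixed points at which the Chern roots of each $V_m$ agree at $p$ modulo $\mathbb Z$. Let $\mathcal T\subset\mathcal O^F$ be the ring of restrictions of holomorphic germs in the equivariant parameters and the Chern roots, periodic in each Chern root and symmetric in the roots of each $V_m$. It contains the indicator function of each block. By (S2),
$$\mathrm{Stab}_\pm(\lambda)\in\eta\,\mathcal T,\qquad\text{where }\eta_\mu=e^{\pi i\,c(P_\mu)}\text{ and }\eta^2\in\mathcal T^\times .$$

Regard $p$ also as a point of the space of all $x$. A *spectral function* is a family $\phi_v=\phi(xv;x)$, $v\in\mathfrak S$. Here $\phi(\xi;x)$ is periodic in $\xi$ and is given by holomorphic germs at the points $(pv;p)$.

**Lemma 3.4.** *Suppose $a(p)\notin\mathbb Q\Lambda$. Each $\phi\in\mathcal T$ extends to a right $\mathfrak S_J$-invariant spectral function. We may take $\phi_v=0$ unless $pv\equiv p\mu u \pmod{\mathbb Z}$ for some $\mu\in F$ and $u\in\mathfrak S_J$. This leaves finitely many $v$.*

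*Proof.* Let $\psi_n(\sum e^{u})=\sum e^{2\pi inu}$. On each block, $\phi$ is a holomorphic function of the equivariant parameters and of finitely many power sums $\psi_n(V_m)$. By (7),
$$(1-e^{2\pi ina})\,\psi_n(V_m)=\sum_{j=m}^{m+\ell-1}\left(\psi_n(\Xi_j)-\psi_n(\Xi^0_j)\right).$$
The factor on the left is a unit, and the right side is an invariant spectral function. Take the zero germ at all other points. Finiteness holds because $a(p)$ has infinite order modulo $\Lambda$. $\square$

### 3.4 Residues

In this section and the next, a *root hyperplane* is a hyperplane $\beta=\beta(p)\in\mathbb Z$ in the space of all $x$. Let $\sigma_\beta$ be the corresponding reflection.

Following [GKV], let $\mathcal H$ consist of the operators $\sum c_vv$ whose coefficients are meromorphic germs at $p$ in this space, subject to two conditions:

- **(H1)** The poles of $c_v$ are simple and lie on root hyperplanes. The sum $c_v+c_{\sigma_\beta v}$ has no pole along the hyperplane of $\beta$.
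- **(H2)** The poles of $c_v/\kappa_v$ lie on root hyperplanes.

A spectral function satisfies $\phi_v=\phi_{\sigma_\beta v}$ on the hyperplane of $\beta$. So if $\sum c_vv\in\mathcal H$, then $\sum c_v\phi_v\,v\in\mathcal H$ and $\sum c_v\phi_v$ is holomorphic.

**Lemma 3.5.** *Suppose $a(p)\notin\mathbb Q\Lambda$.*

1. *The $R_w(y)$ form a basis of $\mathcal H$ over the holomorphic germs.*
2. *Let $\Psi=\sum c_vv\in\mathcal H$ be alternating, with $c_\nu|=0$ for $\nu\in\mathcal F\setminus F$. Then the row vector $(c_\mu/\kappa_\mu)_{\mu\in F}\cdot A^{-1}$, specialized as in (5), has entries in $\mathcal O$.*

*Proof.* (1) Condition (H2) for $R_w$ follows from Lemma 2.1. The residues of $\kappa(u)$ and $b(u,t)$ at integers $u$ are opposite. Hence $R_i(t)$ preserves the periodic functions whose poles lie on hyperplanes $\beta\in\Lambda\setminus\mathbb Z$. So $R_w$ maps trigonometric polynomials to functions holomorphic at $p$.

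At a very general point of the hyperplane of $\beta$, the points $xv$ are congruent modulo $\mathbb Z$ only in pairs $\{v,\sigma_\beta v\}$. Apply $R_w$ to trigonometric polynomials with prescribed jets at these points. This shows that $c_v+c_{\sigma_\beta v}$ and $(\beta-\beta(p))(c_v-c_{\sigma_\beta v})$ are regular there. Thus $R_w\in\mathcal H$.

Conversely, let $w$ be maximal in the support of $\Psi\in\mathcal H$, and consider a root hyperplane. If its root $\beta$ is an inversion of $w$, then $\kappa_w$ has a simple pole along it. Otherwise $\sigma_\beta w>w$, and $c_w$ is regular along it by (H1). Together with (H2), this shows that $c_w/\kappa_w$ is holomorphic. Subtract $(c_w/\kappa_w)R_w$ and continue by induction.

(2) By part 1 and (F1), $\Psi|=\sum e_wR_w|$, where $w$ runs over left minimal elements and $e_w\in\mathcal O$. Let $w$ be maximal with $e_w\ne0$. Since $\Psi|$ is alternating, its support contains $w\mathfrak S_J$. By maximality, $w$ is right maximal, so $w\in\mathcal F$.

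By (F2) we can subtract this term and repeat. Hence only elements of $\mathcal F$ occur. The maximal ones lie in $F$ by assumption, so all of them do. The required row vector is $(e_\lambda)_{\lambda\in F}$. $\square$

### 3.5 Cancellation of poles

**Proposition 3.6.** *For $D$ large, $T^+A^{-1}$ is holomorphic at every point $p$ as in Section 3.3.*

*Proof.* The matrix is unitriangular with respect to $\mathrm{ht}$, so it suffices to treat either it or its inverse.

**Case 1: every block is a single point.** Insert the indicator function of $\mu$ in (S3) and take $\nu=\mu$. This shows that $T^+_{\lambda\mu}\in\mathcal O$.

If $a(p)\in\mathbb Q\Lambda$, then $\chi$ is proportional to $a$. No root specializes to a multiple of $a$, so $A$ is holomorphic at $p$.

Otherwise, extend the indicator function of $\mu$ by Lemma 3.4 and multiply the coefficients of $R_\lambda$ by it. Apply Lemma 3.5(2) to the resulting operator. The entry with index $\mu$ shows that $A_{\lambda\mu}\in\mathcal O$.

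**Preparation for the other cases.** Suppose that some block has more than one point. By the embedding in (S2) and localization, some tangent weight takes a value in $\Lambda$ at $p$. We may take $\chi$ to be this weight, up to sign. It belongs to a finite set independent of $D$, so we may assume $D$ large compared with $\chi$.

The weight $\chi$ is proportional neither to $t_1$ nor to $t_2$. Otherwise, by (2), the Chern roots at $p$ would determine all row lengths or all column lengths of the partitions. In particular, $a(p)\notin\mathbb Q\Lambda$.

The weight of $W'_{km}$ is given by (2) for the box $(L_k+1,1)$. So the weights of $B_\mu$ have the form $\chi_0-\ell Dt_2$, with $\chi_0$ in a finite set independent of $D$. For large $D$ none is proportional to $\chi$, and $\vartheta(B_\mu)$ is a unit.

Put
$$\eta'_v=\exp\Big(\pi i\sum_{m=0}^{\ell-1}(M_m-1)\sum_{j\in J_m}x_{v(j)}\Big),\qquad U_\mu=\eta'_\mu\,\vartheta(B_\mu).$$
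Then $\eta'_v\Delta_v$ is an alternating spectral function. By (7) and (8), $U$ and $\eta$ change by the same sign when a Chern root is shifted by $1$. Hence $U\in\eta\,\mathcal T^\times$.

**Case 2: $\pm\chi$ is not of the form $\tilde a_{k'}-\tilde a_k-nh$ with $k<k'$, $k\not\equiv k' \pmod r$ and $n\ge1$.**

We claim that $C$ in (10) is a unit. By Lemma 3.2 and our assumption, its factors with $k\not\equiv k'$ are units. For $k'=k+jr$ with $j\geq1$, the weights are $-j\ell t_2-n(t_1+t_2)$. Both coefficients are negative, so they are not proportional to any tangent weight. This proves the claim.

Let $\phi\in\mathcal T$, and pair $R_\lambda$ with the spectral function $\eta'\Delta\phi$. The result is holomorphic. By (F1), (F2) and (10), it specializes to
$$|\mathfrak S_J|\;C\sum_{\mu\in F}A_{\lambda\mu}\,\frac{U_\mu\phi_\mu}{\vartheta(N^-_\mu)} .$$
Choose $\phi$ so that $U\phi$ is $\mathrm{Stab}_-(\nu)$ at $-\zeta$. By (S3), $A(T^+)^{-1}$ is holomorphic at $p$.

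**Case 3: $\chi=\tilde a_{k'}-\tilde a_k-nh$ with $k<k'$, $k\not\equiv k' \pmod r$ and $n\ge1$.**

Here $C$ may vanish at $p$. We instead construct elements of $\mathcal H$ that give the rows of $T^+$.

Call $i$ and $i'$ *related* if $x_{i'}-x_i\in\mathbb Zh+\Lambda$ at $p$. The classes of related indices are the translates of $I_k\cup I_{k'}$ and the remaining intervals $I_{k''}$. Let $m_v(i)$ be the index $m$ with $v^{-1}(i)\in J_m$. For $\phi\in\mathcal T$, extended by Lemma 3.4, define
$$\Pi_v=\frac{\prod_{m_v(i')\le m_v(i)}\vartheta(x_{i'}-x_i-h)}{\prod_{m_v(i')<m_v(i)}\vartheta(x_{i'}-x_i)},\qquad c_v=\frac{\phi_v\,\Pi_v}{\eta'_v\Delta_v},\qquad\Psi=\sum_v c_v\,v .$$
The products run over ordered pairs of distinct related indices, modulo $L$. The operator $\Psi$ is alternating.

*We check that $\Psi\in\mathcal H$.* Each root occurs at most once in the denominator of $c_v$, so the poles are simple. The two indices of a root hyperplane are related. Hence replacing $v$ by $\sigma_\beta v$ in the periodic function $\Pi_v/(\eta'_v\Delta_v)$ amounts to replacing $x$ by $x\sigma_\beta$, and this reverses the residue. So (H1) holds. A factor $\vartheta(x_{i'}-x_i-h)$ of $\kappa_v$ that vanishes at $p$ has $i,i'$ related, so it also occurs in $\Pi_v$. So (H2) holds.

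*We check the support condition.* Let $\nu\in\mathcal F$ have $\phi_\nu\ne0$. In each column, the bead weights of $\nu$ agree at $p$, modulo $\mathbb Z$, with those of one fixed $\mu\in F$. For a suitable $u\in\mathfrak S_J$, the permutation $\nu(\mu u)^{-1}$ therefore preserves each finite class of related indices. Hence $\nu$ and $\mu$ have the same $\sum d$.

Since $f_k\le f_{k'}$, a bead of $\nu$ with $d>D$ can only lie, up to translation, at $(k',m)$ with $m<f_{k'}$. It must then match the bead of $\mu$ at $(k,m)$. For large $D$ that bead is unmoved and has weight $\tilde a_k+(m+1)h$. But the weights in row $k'$ are congruent at $p$ to $\tilde a_k+(n+m'+1)h$ with $m'\ge f_{k'}>m$. This contradicts $h\notin\mathbb Q\Lambda$. So $\nu\in F$, and Lemma 3.5(2) applies to $\Psi$.

*We compute the row vector.* Let $N'_\mu$ be the part of $N_\mu$ with $\mathsf A$-weights $\pm(a_{k'}-a_k)$. Pairs within one row contribute a nonzero constant to $\Pi_\mu$. The other pairs contribute $\vartheta(\Omega_{kk'}+\Omega_{k'k})^{-1}$. For large $D$, the terms with $W'$ in Lemma 3.2 vanish for these two rows. With (10) we obtain
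$$\frac{c_\mu}{\kappa_\mu}=\frac{\text{nonzero constant}}{C\,\vartheta(\Omega^0_{kk'})\,\vartheta(\Omega^0_{k'k})}\cdot\frac{\phi_\mu\,\vartheta(N_\mu-N'_\mu)}{U_\mu}\cdot\frac1{\vartheta(N_\mu^+)} .$$

The first factor is a unit. Indeed, $C\vartheta(\Omega^0_{kk'})$ involves only other pairs of rows. By Lemma 3.2, the weights of $\Omega^0_{k'k}$ are congruent at $p$ to $-(n+n')h$ with $n'\ge1$.

Next, $N_\mu-N'_\mu$ is the sum of those terms of (1) whose value at $p$ is not in $\mathbb Zh+\Lambda$, because the terms of $\mathsf A$-weight zero cancel. These terms come in pairs $u,\ h-u$. So $\vartheta(N-N')\in\mathcal T^\times$.

The middle factor therefore runs over all of $\eta\,\mathcal T$ as $\phi$ runs over $\mathcal T$. Make it equal to $\mathrm{Stab}_+(\lambda)$. Lemma 3.5(2) then shows that row $\lambda$ of $T^+A^{-1}$ is holomorphic at $p$. $\square$

*Proof of Theorem 3.1.* By Proposition 3.6, the entries of $T^+A^{-1}$ are entire on $\operatorname{Lie}\mathsf A$. The diagonal entries are $1$. An off-diagonal entry $(\lambda,\mu)$ vanishes unless $\mathrm{ht}(\mu)<\mathrm{ht}(\lambda)$.

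In that case its degree $G_\lambda-G_\mu$ is linear in the coordinates of $\mathsf A$. So the entry is a holomorphic section of a degree zero line bundle on $\mathrm{Ell}_{\mathsf A}(pt)$. Since the heights differ, this bundle varies with $\zeta$ and is nontrivial for generic $\zeta$. Hence the entry is zero. This proves $T^+=A$ for a dense set of $(h,\zeta)$, and so identically. $\square$

## 4. 3d mirror symmetry

### 4.1 Proof of Theorem 0.1

Take $D$ large enough for both $X$ and $X^!$, and put $\epsilon_\mu=(-1)^{|\mu|}$, where $|\mu|$ is the length in $\mathfrak S$. Theorem 3.1, Proposition 2.2 and Lemma 2.1(2) give
$$\left(T^+(X)^{-1}\right)_{\lambda\mu}=\epsilon_\lambda\epsilon_\mu\,E_{w_J\lambda^{-1}w_I,\;w_J\mu^{-1}w_I}(y',x').$$

Let $\iota(i)=-1-i$ and $x^\flat_i=-x_{\iota(i)}$. Conjugation by $\iota$ sends $\sigma_i$ to $\sigma_{-2-i}$, and $\beta_{-2-i}(x^\flat)=\beta_i(x)$. Therefore
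$$E_{wv}(x,y)=E_{\iota w\iota,\,\iota v\iota}(x^\flat,y^\flat).$$

The element $\iota w_J\mu^{-1}w_I\iota$ is left minimal and right maximal for the intervals of $X^!$, and its diagram is that of $\mu^!$. The pair $(y'^\flat,x'^\flat)$ satisfies (5) and (6) for $X^!$, with $\alpha^!_k=\zeta_{-k}$ and $\zeta^!_m=\alpha_{-m}$. With these parameters, Theorem 3.1 for $X^!$ gives
$$\left(T^+(X)^{-1}\right)_{\lambda\mu}=\epsilon_\lambda\epsilon_\mu\,T^+_{\lambda^!\mu^!}(X^!).\tag{11}$$
Invert both sides and apply (S3) to $X^!$. $\square$

### 4.2 The duality interface

By (6) and (8), the Kähler parameters $z_m$ of each variety become integral characters of the torus of the other.

**Corollary 4.1.** *There is a holomorphic section $\mathfrak m$ of a line bundle on the fiber product of $\mathrm{Ell}_{\mathsf T}(X)$ and $\mathrm{Ell}_{\mathsf T^!}(X^!)$ over the curve of $h$, such that*
$$\mathfrak m|_{X\times\lambda^!}=\epsilon_\lambda\,\vartheta(N^-_{\lambda^!})\,\mathrm{Stab}_+(\lambda),\qquad \mathfrak m|_{\mu\times X^!}=\epsilon_\mu\,\vartheta(N^+_\mu)\,\mathrm{Stab}_-(\mu^!).$$

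*Proof.* By Theorem 0.1, the two formulas agree at each point $(\mu,\lambda^!)$. Their common degree is thus the sum of the two forms in (S2) and a constant form. So they define a meromorphic section of one line bundle. By (S2), the pushforward of this bundle to the base is locally free.

The first formula shows that the section is regular wherever the fixed points of $X^!$ are separated and $\mathrm{Stab}_+$ has no Kähler pole. The excluded divisors depend only on $(\zeta,h)$ and involve $\zeta$. In the same way, the second formula gives regularity outside divisors that depend only on $(\alpha,h)$ and involve $\alpha$. The two families meet in codimension two, so Hartogs' theorem applies. $\square$

### 4.3 K-theoretic limits

Here we use multiplicative variables and the curve $\mathbb C^\times/q^{\mathbb Z}$, as in [K]. A slope $\mathsf w\in\mathbb Q^\ell$ gives an element $e^{2\pi i\mathsf w}$ of the torus of $X^!$. Let $Y_{\mathsf w}\subset X^!$ be its fixed locus.

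**Corollary 4.2.** *Let $X$ be any Nakajima variety of affine type $A$, with any chamber. Let $\varepsilon$ be a small ample or anti-ample slope such that $\mathsf w+\varepsilon$ is regular. Then*
$$\lim_{q\to0}T^+(a,zq^{\mathsf w})=\mathscr L_{\mathsf w}\,Z'(z,\hbar)\,\mathscr L_{\mathsf w}^{-1}\cdot K^{[\mathsf w+\varepsilon]} .$$
*Here $K^{[\mathsf w+\varepsilon]}$ is the normalized matrix of K-theoretic stable envelopes of $X$, and $\mathscr L_{\mathsf w}$ is the diagonal matrix of the fractional line bundle $\mathsf w$.*

*The transpose of $Z'$ is conjugate, by a diagonal matrix of signed powers of $\hbar$, to the normalized matrix of K-theoretic stable envelopes of $Y_{\mathsf w}$ with small ample or anti-ample slope, respectively. In particular, the wall $R$-matrix of $X$ at $\mathsf w$ is diagonally conjugate to the wall $R$-matrix of $Y_{\mathsf w}$ at $0$ for the opposite chamber.*

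*Proof.* These statements are derived for mirror pairs in [K, §§2.4–2.6] and [KS2]. The factorization, and the expression of $Z'$ as an iterated limit of $T^+$, do not involve the mirror. Mirror symmetry enters only through the equality of restriction matrices. It turns that limit into the equivariant limit for $X^!$, which is computed for Nakajima varieties in [KS1] and [K, Chapter 1]. Theorem 0.1 supplies this equality. $\square$

### 4.4 Application: Hilbert scheme

Let $r=\ell=1$, so that $X=\mathrm{Hilb}(\mathbb C^2,n)$. In additive notation again, $\alpha=(t_1-t_2)/2$ and $\zeta=z+h/2$.

**Theorem 4.3.** *The Hilbert scheme is self-dual. With $\lambda'$ the transposed partition,*
$$T^+(\alpha,\zeta,h)^{-1}=T^+(\zeta,\alpha,h),\qquad T^+_{\lambda\mu}(\alpha,\zeta,h)=T^+_{\mu'\lambda'}(\zeta,\alpha,-h).$$

*Proof.* The Maya diagrams depend only on $m-k$, so $X^!=X$ and $\mu^!=\mu$. If $m_1>\dots>m_L$ are the columns of the beads in row $0$, the length of $\mu$ is
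$$\sum_{i<j}(m_i-m_j)\equiv(L-1)\sum_i m_i\pmod 2 .$$
Its parity does not depend on $\mu$, so (11) is the first identity.

By (S3) it follows that $T^+_{\lambda\mu}(\alpha,\zeta,h)=T^-_{\mu\lambda}(\zeta,-\alpha,h)$. Exchanging the coordinates of $\mathbb C^2$ turns the right side into $T^+_{\mu'\lambda'}(-\zeta,-\alpha,h)$. Finally, $b$ and $g$, and hence $E$, are unchanged when $x,y,h$ all change sign. $\square$

The dual here is $X$ itself with the opposite chamber, so the attracting order is reversed. Together with Corollary 4.1, this verifies all three conditions of [K, §2.2] for the Hilbert scheme.

Kononov and Smirnov derive from this self-duality the conjecture of Gorsky and Neguț [GN]; see [K, §2.7] and [KS2]. The conjecture identifies the wall $R$-matrix at a slope with denominator $b$, up to diagonal conjugation, with the transition matrix between the standard and costandard bases of the Fock module of $U_\hbar(\widehat{\mathfrak{gl}}_b)$. By Theorem 4.3, their derivation no longer rests on a conjecture.

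## 5. Explicit example

Take $\mathrm{Hilb}(\mathbb C^2,2)$ with $s_0=0$ and $D=2$. Let $\pi(j)=j+1$. The partitions $(2)$ and $(1,1)$ correspond to $\pi\sigma_0\sigma_1\sigma_0$ and $\pi\sigma_0$, and
$$R_{(2)}=\pi\,R_0(2\zeta)\,R_1(\zeta-\tfrac h2)\,R_0(-h).$$
Two subwords contribute to the coefficient of $\widehat{\pi\sigma_0}$:
$$A_{(2),(1,1)}=\Phi(\alpha,\zeta)-\Phi(\zeta,\alpha),\qquad \Phi(\alpha,\zeta)=\frac{\vartheta(h)\,\vartheta(\alpha+2\zeta-\frac h2)\,\vartheta(\zeta+\frac h2)}{\vartheta(\alpha-\frac h2)\,\vartheta(2\zeta)\,\vartheta(\zeta-\frac h2)} .$$
After exchanging $t_1$ and $t_2$ and dividing by the diagonal entry, the matrix printed in [K, §4.3] gives the same two terms. Their antisymmetry under $\alpha\leftrightarrow\zeta$ is the first identity of Theorem 4.3 for $n=2$.
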